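\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\ff{{\mathbb F}}
\def\integ{{\mathbb Z}}
\def\aff{{\mathbb A}}
\def\proj{{\mathbb P}}
\def\gp{{\mathbb G}}
\def\ql{{\overline{\mathbb Q}_\ell}}
\def\calo{{\mathcal O}}
\def\cale{{\mathcal E}}
\def\calf{{\mathcal F}}
\def\calg{{\mathcal G}}
\def\calj{{\mathcal J}}
\def\calk{{\mathcal K}}
\def\call{{\mathcal L}}
\def\calm{{\mathcal M}}
\def\calp{{\mathcal P}}
\def\calr{{\mathcal R}}
\def\calv{{\mathcal V}}
\def\bfr{{\mathbf R}}
\newcommand{\til}[1]{{\widetilde{#1}}}
\newcommand{\ang}[1]{{\langle #1\rangle}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sur}{Sur}
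\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\mul}{mul}

\begin{document}

\title[The distribution of $p$-torsion in characteristic $p$]{The distribution of $p$-torsion in hyperelliptic Jacobians in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $r$ a natural number. For every sufficiently large power $q$ of $p$, we show that the average number of surjections from the class group of a quadratic extension of $\ff_q(x)$ onto $(\integ/p)^r$ tends to the Cohen--Lenstra value as the genus tends to infinity, with a power saving. Similarly, every \'etale form of $(\integ/p)^r$ embeds in a hyperelliptic Jacobian once on average. It follows that the $p$-rank of the class group obeys the Cohen--Lenstra law when the genus and $q$ tend to infinity in any order. The proof computes, in a linear range of degrees, the $\ell$-adic cohomology of the wildly ramified cover of the space of hyperelliptic curves which parametrizes $r$ independent points of order $p$.
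\end{abstract}

\maketitle

\section{Introduction}

The heuristics of Cohen and Lenstra \cite{CL} make sense for function fields at every odd prime, the characteristic included. At that prime they raise the following question.
\begin{quotation}
Over a fixed finite field of characteristic $p$, how is the $p$-torsion of the Jacobian of a hyperelliptic curve of large genus distributed?
\end{quotation}

Much is known for torsion of order prime to $p$. Ellenberg, Venkatesh and Westerland \cite{EVW} proved homological stability for the relevant Hurwitz spaces, and obtained the Cohen--Lenstra law when first the genus and then $q$ tends to infinity. Landesman and Levy \cite{LL} computed the stable homology, and with it each moment of odd order prime to $q$, for $q$ large in terms of the moment. See \cite{Ma} for secondary terms, and \cite{LT} for a formulation with \'etale group schemes. These arguments compare a tame Hurwitz space with its complex counterpart.

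For $p$-torsion there is no such comparison. The points of order $p$ form a local system only where the $p$-rank is constant, and it is wildly ramified where the $p$-rank drops. Cais, Ellenberg and Zureick-Brown \cite{CEZB} proposed a model by random Dieudonn\'e modules, in which the group of rational $p$-power torsion points still follows the Cohen--Lenstra law. For fixed genus and $q\to\infty$, the distribution of that group is given by the monodromy theorem of Achter and Pries \cite{AP}, as Achter explains in \cite[Sec.\ 5]{Achter}. That argument gives no information for fixed $q$.

Here we treat fixed $q$ and growing genus. Let $\mathcal H_n(q)$ be the set of monic squarefree $f\in\ff_q[x]$ of degree $n$, and let $\Cl_f$ be the class group of $\ff_q[x,\sqrt f]$. Let $\epsilon(n)$ be the rank of the unit group of this ring: it is $0$ for odd $n$ and $1$ for even $n$. We show (Theorem \ref{thmain}) that for each odd prime $p$ and each $r$ there are $q_0$ and $\delta>0$ such that, for every power $q\ge q_0$ of $p$ and all large $n$,
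\begin{equation}
\label{eqintro}
\frac{1}{\#\mathcal H_n(q)}\sum_{f\in\mathcal H_n(q)}\#\Sur\bigl(\Cl_f,(\integ/p)^r\bigr)=p^{-r\epsilon(n)}+O_{p,r}(q^{-\delta n}).
\end{equation}
The same theorem computes the average number of embeddings into the Jacobian of any \'etale group scheme killed by $p$. As a consequence (Corollary \ref{corlaw}), the proportion of imaginary quadratic function fields whose class number is prime to the characteristic tends to $\prod_{i\ge1}(1-p^{-i})$ as $n$ and $q$ tend to infinity in any order.

Thus, for groups of exponent $p$, the theorems of \cite{EVW} and \cite{LL} hold at the prime which they exclude. As in \cite{LL}, the bound $q_0$ depends on the moment, so we do not obtain the exact distribution for any single $q$. We do not treat torsion of order $p^2$, and our constants are not explicit.

The geometric statement behind \eqref{eqintro} concerns the space of hyperelliptic curves with $r$ independent logarithmic differentials. Its smooth locus has the cohomology of the space of squarefree polynomials, in a range of degrees linear in $n$ (Theorem \ref{thcoh}).

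Section \ref{secdiff} recalls the Cartier operator and the symplectic bundle of exact differentials. In Section \ref{secgeneric} we show that, outside a set of curves of codimension linear in $n$, solutions of Cartier equations satisfy no linear or quadratic relations of small height. Section \ref{seclocal} deduces that smoothing a node does not change the singularities which occur where the $p$-rank drops. These singularities are complicated, and we never need to describe them.

Section \ref{seccoh} computes the cohomology. Artin's vanishing theorem shows that low-degree cohomology is controlled by nodal curves, which are sorted by the residues of the differentials at the nodes. Many nonzero residues force the cohomology to be trivial. Near a cusp, a zero residue can be deformed into a nonzero one, because the relevant local model is normal. This last step is special to characteristic $p$. Points are counted in Section \ref{secdist}.

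Several ingredients have precedents. The symplectic form on exact differentials is Raynaud's \cite{Raynaud}. Garton, Thunder and Weir \cite{GTW} used the linearity of the Cartier operator over $\ff_q[x^3]$ to study $a$-numbers in characteristic three. Our spectral sequence of nodes plays the role of the Koszul complex of \cite{EVW}. Sawin \cite{Sawin} combined perversity with Katz's bounds on Betti numbers to obtain estimates over a fixed field.

\section{Logarithmic and exact differentials}
\label{secdiff}

\subsection{Notation}

Fix an odd prime $p$ and an integer $r\ge0$. All constants may depend on $p$ and $r$. Put $\kappa=(p-1)/2$ and $k=\overline\ff_p$. Cohomology is taken over $k$ with coefficients in $\ql$, where $\ell\ne p$.

Let $\varphi$ be a polynomial over an $\ff_p$-algebra. We write $\varphi^F=\varphi(x^p)$, and $\varphi^\sigma$ for the result of raising the coefficients of $\varphi$ to the $p$-th power. Set
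\[
\Psi\Bigl(\sum a_jx^j\Bigr)=\sum a_{pj+p-1}x^j,\qquad A_f\varphi=\Psi(f^\kappa\varphi).
\]
Then
\begin{equation}
\label{eqrules}
A_f(v^F\varphi)=vA_f\varphi,\qquad A_{su}\varphi=A_u(s^\kappa\varphi),\qquad A_{w^2f}(w\varphi)=w^\sigma A_f\varphi.
\end{equation}
Over a field, the first rule extends $A_f$ to rational functions. On the curve $y^2=f$, the Cartier operator sends $\varphi\,dx/y$ to $(A_f\varphi)^{\sigma^{-1}}dx/y$. We call $\varphi$ \emph{exact} if $A_f\varphi=0$.

Let $V_n$ be the affine space of polynomials of degree at most $n$, and let $g=\lfloor(n-1)/2\rfloor$. We also regard $f\in V_n$ as a binary form of degree $2g+2$, and may then change the coordinate on $\proj^1$. Define
\[
X_n=\{(f,h_1,\dots,h_r): f\in V_n,\ \deg h_i<g,\ A_fh_i=h_i^\sigma\}.
\]
The equations express the $p$-th power of each coefficient of $h=(h_i)$ as a linear form in $h$, so $X_n\to V_n$ is finite and flat. Let $X_n^*\subset X_n$ be the open set where the $h_i$ are linearly independent. The space of linear relations among the $h_i$ is stable under Frobenius, so independence over $k$ and over $\ff_p$ are equivalent. The group $\gp_m$ acts by $(f,h)\mapsto(\lambda^2f,\lambda h)$.

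Suppose that $f$ is squarefree of degree $n$, and let $J_f$ be the Jacobian of $y^2=f$. The map which sends a divisor class $\Xi$ with $p\,\Xi=\operatorname{div}z$ to $dz/z$ is a Galois-equivariant isomorphism from $J_f[p](k)$ to the group of regular differentials fixed by the Cartier operator \cite[Prop.\ 10]{Serre}. So the fiber of $X_n^*$ at $f$ parametrizes $r$ independent points of order $p$ on $J_f$.

\subsection{The bundle of exact differentials}

Let $F:\proj^1\to\proj^1$ be the map $x\mapsto x^p$, and let $L=\calo(g-1)$. Given a factorization $f=su$ of binary forms, put $L_s=\calo(g-1+\kappa\deg s)$. Then $A_u$ is a map of vector bundles $F_*L_s\to L$. Let $E_u$ be its kernel. A local section $\eta$ of $E_u$ satisfies $u^\kappa\eta=G'$ for some $G$, and we set
\[
\ang{\eta,\eta_1}=\Psi(Gu^\kappa\eta_1)/u^\sigma.
\]
This is independent of $G$, and it is alternating because $\Psi$ kills derivatives.

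\begin{lemma}
\label{lempairing}
Suppose that $u$ has at most double roots in every fiber. Then $A_u$ is surjective, $E_u$ is a vector bundle of rank $p-1$, and $\ang{\cdot,\cdot}$ is a perfect pairing with values in $\calo(\deg s-2)$.

Over a field, let $a$ be a simple root of $u$. The fiber of $E_u$ at $a^p$ contains an element $e_a\equiv(x-a)^{p-1}\bmod(x-a)^p$, and on that fiber
\begin{equation}
\label{eqea}
\ang{e_a,\eta}=\eta(a)/\kappa u'(a).
\end{equation}
\end{lemma}

\begin{proof}
The universal family of such $u$ has a smooth base, and $u^\sigma=0$ is a reduced divisor. So it suffices to work over a field, near a point $a$ where $u$ has order $e\le2$. Put $z=x-a$. Surjectivity holds because $e\kappa\le p-1$.

There is a local basis of $E_u$ whose primitives $G$ are the $z^i$ with $e\kappa<i\le e\kappa+p$ and $p\nmid i$. For two such exponents, $\Psi(z^i(z^j)')$ equals $j(x-a^p)^e$ if $i+j=(e+1)p$, and is zero otherwise. Since $u^\sigma$ has order $e$ at $a^p$, the pairing is perfect. For $e=1$ we take $e_a$ to have primitive $u'(a)^\kappa z^{\kappa+p}/\kappa$, and \eqref{eqea} follows from the leading terms.
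\end{proof}

We next compute the effect of varying $u$. Work over $k$, with $u$ as in Lemma \ref{lempairing}, and suppose that $\infty$ is not a root of $f$. Write $u=u_1u_2$, where $u_1$ collects the simple roots. Let $D$ be a polynomial with $D^F$ prime to $u$, and write $D$ also for its divisor of zeros. Call a polynomial $v$ \emph{admissible} if $\deg v\le\deg u$ and $u_2D^F$ divides $v$.

The derivative of $A_u$ in the direction $v$ is $\dot A_v\varphi=A_u(\kappa v\varphi/u)$. Let $\calp$ be a vector bundle and $\Pi:\calp\to F_*L_s$ a map. For admissible $v$, the map $\dot A_v\Pi:\calp\to L(-D)$ has a boundary class in $\Ext^1(\calp,E_u(-D))$. By Serre duality and Lemma \ref{lempairing}, the dual of this space is $H^0(\calp\otimes E_u(-\deg s)(D))$. Write $\mul:k(x)\otimes_{k(x^p)}k(x)\to k(x)$ for multiplication.

\begin{lemma}
\label{lemobstruction}
Suppose that $w$ is orthogonal to the classes of $\dot A_v\Pi$ for all admissible $v$, and put $Q=D^F\mul((\Pi\otimes1)w)$. Then $Q$ is a polynomial of degree at most $\deg u-4+p\deg D$, and
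\[
Q\equiv c_0u'\pmod{u_1}\qquad\text{for a polynomial $c_0$ with }\deg c_0\le p\deg D-2.
\]
\end{lemma}

\begin{proof}
The first assertion is a count of degrees. The rational map $\kappa v\Pi/u$ lifts $\dot A_v\Pi$, and it is regular away from the roots $a$ of $u_1$. At such a root it differs from a regular local lift by an exact element with polar part
\[
\frac{\kappa\,v(a)\Pi(a)}{u'(a)}\cdot\frac{e_a}{(x-a)^p}.
\]
Write $v=u_2D^Fv_1$. By \eqref{eqea}, the Serre pairing with $w$ is, up to sign,
\[
\sum_{u_1(a)=0}\frac{v_1(a)Q(a)}{u_1'(a)u'(a)}.
\]
Let $c_0$ be the polynomial of degree less than $\deg u_1$ which interpolates $Q/u'$ at the roots of $u_1$. The sum is the coefficient of $x^{-1}$ in the expansion of $v_1c_0/u_1$ at infinity. It vanishes whenever $\deg v_1\le\deg u_1-p\deg D$, which gives the bound on $\deg c_0$.
\end{proof}

\section{Generic curves}
\label{secgeneric}

Say that a binary form $f$ of degree $2g+2$ is \emph{$d$-balanced} if $f=w^2f_1$, where $\deg w\le d$, the form $f_1$ is squarefree, and $H^0(E_{f_1}(-d))=0$. Here $E_{f_1}$ is formed with $s=1$ and with the genus $g_1$ of $y^2=f_1$.

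\begin{lemma}
\label{lembalanced}
The forms which are not $d$-balanced have codimension at least $d$. If $f=su$ is $d$-balanced and $u$ has at most double roots, then $E_u$ is a sum of line bundles of degrees between $-d-1$ and $d-1+\deg s$.
\end{lemma}

\begin{proof}
The condition $\deg w>d$ has codimension greater than $d$. Consider the pairs $(f_1,\eta)$ with $0\ne\eta\in H^0(\calo(g_1-1-pd))$ and $A_{f_1}\eta=0$. Apply Lemma \ref{lemobstruction} with $\calp=\calo(d)$, $\Pi=\eta$ and $D=1$. The polynomial $Q$ is divisible by $f_1$ and has smaller degree, so it vanishes. As $Q$ is the product of $\eta$ and the dual vector, the latter vanishes too. Hence the $g_1-d$ equations have independent differentials. There are $g_1-pd$ coefficients in $\eta$, so the $f_1$ which occur have codimension at least $(p-1)d$.

By self-duality, the summands of $E_{f_1}$ have degree at least $-d-1$. Multiplication by $s^\kappa w$ embeds $E_{f_1}$ in $E_u$, so the same holds for $E_u$. Self-duality of $E_u$ gives the upper bound.
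\end{proof}

The \emph{height} of a rational function is the larger of the degrees of its numerator and denominator. Call a rational function \emph{$H$-small} if its numerator has degree at most $g+H$ and its denominator has degree at most $H$. An \emph{$H$-system} for $f$ is a tuple $\varphi_1,\dots,\varphi_N$ of $H$-small functions such that
\begin{equation}
\label{eqsystem}
A_f\varphi_i=\sum_j\theta_{ij}\varphi_j^\sigma
\end{equation}
for some rational functions $\theta_{ij}$ of height at most $H$. A system may be reordered, or padded with zeros.

\begin{proposition}
\label{propindep}
Fix $N\ge2p$. There is an $\varepsilon>0$ such that, for all large $g$, the following hold for every $f\in V_{2g+2}(k)$ outside a closed set of codimension at least $\varepsilon g$, and every $\varepsilon g$-system $\varphi_1,\dots,\varphi_N$ for $f$.
\begin{enumerate}
\item[(a)] If $\sum_{j=1}^px^{j-1}\varphi_j=0$, then $\varphi_1=\dots=\varphi_p=0$.
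\item[(b)] Let $T=\sum_{j=1}^p\varphi_j\otimes\varphi_{p+j}\in k(x)\otimes_{k(x^p)}k(x)$. If $\mul(T)=cf+c_0f'$, with $c$ and $c_0$ of height at most $\varepsilon g$, then $T$ is antisymmetric.
\end{enumerate}
\end{proposition}

\begin{proof}
The idea is to differentiate a relation with respect to one branch point at a time.

\emph{Reductions.} The set of $f$ admitting a counterexample is constructible. If the proposition fails, then along some sequence $g\to\infty$ there are families of counterexamples, with all heights $o(g)$, in which $f$ sweeps out a set of codimension $o(g)$. By Lemma \ref{lembalanced} we may assume that $f=w^2f_1$ is $o(g)$-balanced.

Using \eqref{eqrules}, replace $f$ by $f_1$ and $\varphi_i$ by $\varphi_i/w$. Rescale $f$ to be monic, and clear the denominators of the $\varphi_i$ with a $p$-th power. The functions $\theta_{ij}$, $c$ and $c_0$ depend on $o(g)$ parameters, so we may take them to be constant in the family.

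We now have a sequence of irreducible varieties of counterexamples $(f,\varphi)$, of dimension at least $2g-o(g)$. In them, $f$ is monic and squarefree of degree $2g-o(g)$, and the $\varphi_i$ are polynomials of degree at most $g+o(g)$. Let $\Omega_g$ be a separable closure of the function field, and from now on let $(f,\varphi)$ be the generic point. ``Root'' will mean root of $f$.

A $k$-derivation $\delta$ of $\Omega_g$ acts on $\Omega_g(x)$ with $\delta x=0$. Put
\[
\nabla_\delta\varphi=\delta\varphi-\frac{\delta f}{2f}\varphi=\delta\varphi+\frac\varphi2\sum_{f(b)=0}\frac{\delta b}{x-b}.
\]
Since $\kappa=-1/2$ in $k$, we have $\delta(A_f\varphi)=A_f\nabla_\delta\varphi$. Thus $\nabla_\delta$ preserves exactness. Moreover $\delta$ kills the right side of \eqref{eqsystem}, so every $\nabla_\delta\varphi_i$ is exact.

A derivation which kills all the roots is determined by the $\delta\varphi_i$. These are exact polynomials of degree at most $g+o(g)$, and they lie in a space of dimension $o(g)$ by Lemma \ref{lembalanced}. So the vectors $(\delta b)_b$ fill a subspace of codimension $o(g)$. There is therefore a set $\Sigma$ of $o(g)$ roots with the following property: each root $a\notin\Sigma$ admits a derivation $\delta_a$ with $\delta_aa=1$ and $\delta_ab=0$ for all roots $b\notin\Sigma\cup\{a\}$. Write $\nabla_a=\nabla_{\delta_a}$.

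\emph{Passage to the limit.} Fix a nonprincipal ultrafilter on our sequence, and interpret $o(g)$ along it. Let $\calf$ be the ultraproduct of the fields $\Omega_g(x)$. Let $\calk\subset\calf$ be the subfield of elements of height $o(g)$, and $\calk'\subset\calk$ the subfield of functions of $x^p$. Then $1,x,\dots,x^{p-1}$ is a basis of $\calk$ over $\calk'$.

A root now means a sequence of roots. A sequence of sets of roots has a limiting density, and ``almost all'' means outside such a set of density zero. Two facts follow from counting zeros:
\begin{itemize}
\item a nonzero element of $\calk$ is a unit at almost all roots;
\item a nonzero $o(g)$-small function is nonzero on a set of roots of density at least $1/2$.
\end{itemize}

Let $\cale\subset\calf$ be the $\calk'$-space of exact $o(g)$-small functions. The form $\ang{\cdot,\cdot}^F$ takes values in $\calk'$ on $\cale$. By Lemmas \ref{lempairing} and \ref{lembalanced}, it is perfect and $\dim\cale=p-1$. Let $\calv\subset\calf$ be the $\calk'$-span of $\cale$ and the $\varphi_i$. Extend a basis of $\cale$, by some of the $\varphi_i$, to a basis $(\omega_i)$ of $\calv$. Each $\nabla_a\omega_i$ lies in $\cale$. So $\nabla_a$ acts on $\calv$, on $\calv_\calk=\calv\otimes_{\calk'}\calk$, and on $\sym^2\calv$.

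In each of these spaces, the elements whose coordinates are regular at $a$ form a lattice. For a subspace $\calr$, let $\calr[a]$ be the reduction modulo $(x-a)^p$ of its intersection with the lattice. Any given basis of $\calr$ yields a basis of $\calr[a]$ for almost all $a$. In particular, for almost all $a$, the space $\cale[a]$ is the fiber of $E_f$ at $a^p$. Then $(x-a)^p\nabla_a$ preserves the lattices, and by the formula for $\nabla_a$ it induces on $\calv[a]$ the linear map
\begin{equation}
\label{eqNa}
N_a\omega=\tfrac12\omega(a)e_a.
\end{equation}
If a subspace $\calr$ is stable under all the $\nabla_a$, then $\calr[a]$ is stable under $N_a$ for almost all $a$.

\emph{Step 1: the roots at which a nonzero $\eta\in\cale$ vanishes have density less than $1/2$.} Suppose that this set $I$ has density at least $1/2$. By the degree bound, almost all $a\in I$ are simple zeros of $\eta$. Let $\cale_I\subset\cale$ be the subspace of elements which vanish at almost all points of $I$. It contains each $\nabla_a\eta$, since $\delta_a$ fixes almost all roots.

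For almost all $a\in I$, evaluation at $a$ kills $\cale_I[a]$. Also $N_a\eta=0$, so $\nabla_a\eta$ lies in the lattice at $a$. It therefore vanishes at $a$. But differentiating $\eta(a)=0$ gives $(\delta_a\eta)(a)=-\eta'(a)$, so $(\nabla_a\eta)(a)=-\eta'(a)/2\ne0$, a contradiction.

\emph{Step 2: the map $\mul:\calv_\calk\to\calf$ is injective.} Let $\partial$ act on $\calv_\calk$ by differentiating coordinates with respect to $x$. A $\partial$-stable subspace is spanned by elements of $\calv$, as one sees from its reduced echelon basis.

Suppose that the kernel $\calr$ is nonzero. It is stable under the $\nabla_a$. It is not stable under $\partial$, since $\calr\cap\calv=0$. Choose $\gamma=\sum\gamma_i\omega_i\in\calr$ with $\mul(\partial\gamma)\ne0$, and let $I$ be the set of roots where $\mul(\partial\gamma)$ is nonzero. It has density at least $1/2$. For almost all $a\in I$,
\[
N_a\gamma=\tfrac12\Bigl(\sum\gamma_i(x)\omega_i(a)\Bigr)e_a,
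\]
and the scalar factor has a simple zero at $x=a$. Therefore $(x-a)e_a$ lies in $\calr[a]\cap\cale_\calk[a]$, which equals $(\calr\cap\cale_\calk)[a]$ for almost all $a$.

Since $\calr\cap\cale_\calk\ne\cale_\calk$, some nonzero $\lambda=\sum\lambda_i\omega_i\in\cale_\calk$ is orthogonal to it. By \eqref{eqea},
\[
\sum\lambda_i(x)\omega_i(a)\equiv0\pmod{(x-a)^{p-1}}
\]
for almost all $a\in I$. In other words, $\mul(\partial^j\lambda)$ vanishes at these roots for $0\le j\le p-2$. As $\dim\cale=p-1$, the span of these $\partial^j\lambda$ is $\partial$-stable, so it contains a nonzero element of $\cale$. That element vanishes at almost all points of $I$, contrary to Step 1.

This rules out a counterexample to (a).

\emph{Step 3: no nonzero $T\in\sym^2\calv$ has $\mul(T)\in\calk f+\calk f'$.} Let $\calr_2\supset\calr_1\supset\calr_0$ be the preimages in $\sym^2\calv$ of $\calk f+\calk f'$, of $\calk f$, and of $0$. For $T\in\calr_2$ we can write uniquely
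\[
\mul(T)/f=c(T)+c_0(T)f'/f.
\]
We have $\mul(\nabla_aT)/f=\delta_a(\mul(T)/f)$ and $\delta_a(f'/f)\in\calk$. So the $\calr_i$ are stable under $\nabla_a$, and the injections $c_0:\calr_2/\calr_1\to\calk$ and $c:\calr_1/\calr_0\to\calk$ carry $\nabla_a$ to $\delta_a$. Since $\delta_a$ preserves regularity at $a$, we obtain $N_a\calr_i[a]\subset\calr_{i-1}[a]$ for $i=1,2$ and almost all $a$.

Let $T=\sum T_{ij}\omega_i\omega_j$ be nonzero, with $(T_{ij})$ symmetric. By \eqref{eqNa},
\[
N_aT=e_a\cdot\sum T_{ij}(a)\omega_j(a)\,\omega_i.
\]
This is a product of two vectors, and it is nonzero on a set of roots of density at least $1/2$.

Suppose that $\calr_2\ne0$. Applying this observation twice shows first that $\calr_1\ne0$, and then that $\calr_0[a]$ contains a nonzero product for a set of roots of positive density. The subspaces which contain a nonzero product form a closed subset of the Grassmannian, defined over $\ff_p$. Its equations, evaluated at $\calr_0$, are elements of $\calk'$ which vanish at a positive density of roots, so they are zero. Hence $\calr_0$ contains a nonzero product $v_1v_2$ after extension of scalars to an algebraic closure.

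Now replace each $\Omega_g$ by its algebraic closure, and $\calk$ and $\calf$ accordingly. The $\omega_i$ remain independent over $\calk$, since a relation of given degree is a solution of a linear system. The extension $\calf/\calk$ is separable, as $x$ is a $p$-basis of $\calk$ and is not a $p$-th power in $\calf$. Also $\calk$ is algebraically closed in $\calf$, by the rational root theorem. So $\overline\calk\otimes_\calk\calf$ is a domain. In it, $\mul(v_1)$ and $\mul(v_2)$ are nonzero elements with product zero. This contradiction shows that $\calr_2=0$.

The tensor $T$ in (b) thus has image zero in $\sym^2\calv$, so it is antisymmetric.
\end{proof}

Apply Proposition \ref{propindep} with $N=r+2p$. Put $d=\lfloor\varepsilon_1g\rfloor$, where $\varepsilon_1>0$ is so small that the finitely many quantities of size $O(d)$ below are at most $\varepsilon g$, and are small compared with $g/p$. Take the exceptional set of the proposition together with the forms which are not $d$-balanced, and form the closure of the $\gl_2$-orbit of this union. We call $f$ \emph{generic} if it lies outside that closure. For large $n$, the non-generic locus in $V_n$ has codimension at least $\delta_0n$, where $\delta_0>0$ is a constant.

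\begin{corollary}
\label{cornorel}
If $(f,h)\in X_n^*(k)$ and $f$ is generic, then the $h_i$ satisfy no nontrivial relation $\sum c_ih_i=0$ with polynomials $c_i$ of degree at most $9pd$.
\end{corollary}

\begin{proof}
Write $c_i=\sum_{j<p}x^jc_{ij}^F$. The $h_i$, together with the $p$ polynomials $\sum_ic_{ij}^Fh_i$, form an $O(d)$-system. By Proposition \ref{propindep}(a), the latter polynomials vanish. Applying $A_f$ gives $\sum_ic_{ij}h_i^\sigma=0$. So a nontrivial relation yields one whose degree is smaller by a factor of $p$, and eventually a constant one.
\end{proof}

\section{Local structure}
\label{seclocal}

\subsection{Collisions of branch points}

Let $\calj_e$ be the scheme of pairs $(c,\hat h)$, where $c$ is monic of degree $e$ and $\hat h$ is an $r$-tuple of residue classes modulo $c^{\kappa+1}$, subject to
\[
A_c\hat h\equiv\hat h^\sigma\pmod{c^\sigma}.
\]
These $re$ equations prescribe the $p$-th powers of the coefficients of $\hat h\bmod c$. So $\calj_e$ is a complete intersection, flat over the space of $c$. It is smooth over that space where $c$ has at most double roots, since $A_c$ is then surjective.

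\begin{lemma}
\label{lemmodel}
Fix $e_1,\dots,e_m$ with sum at most $3d$. Let $W$ parametrize the following data:
\begin{itemize}
\item a point $(f,h)\in X_n^*$, with $f$ generic of degree $n$;
\item a factorization $f=f_1c_1\cdots c_m$ into pairwise coprime factors, with $f_1$ squarefree and $c_j$ monic of degree $e_j$;
\item square roots $\rho_j$ of $f/c_j$ modulo $c_j^{\kappa+1}$.
\end{itemize}
Then the map $W\to\prod\calj_{e_j}$ given by the pairs $(c_j,h/\rho_j)$ is smooth.
\end{lemma}

\begin{proof}
Modulo $c_j^\sigma$, we have $A_fh-h^\sigma\equiv\rho_j^\sigma(A_{c_j}\hat h-\hat h^\sigma)$, where $\hat h=h/\rho_j$. Put $c=\prod c_j$. If we impose $A_fh=h^\sigma$ only modulo $c^\sigma$, we therefore get a scheme which is smooth over $\prod\calj_{e_j}$. It remains to show that every $r$-tuple of polynomials of degree less than $g$, divisible by $c^\sigma$, is the first-order variation of $A_fh$ under some variation with $\delta f\equiv0\bmod c^{p+1}$ and $\delta h\equiv0\bmod c^{\kappa+1}$.

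Let $s$ be the binary form $c$, multiplied by the linear form vanishing at $\infty$ if $n$ is odd. Since $A_f$ is surjective at $\infty$, a preliminary variation of $h$ reduces us to tuples divisible by $s^\sigma$. Change the coordinate so that $\infty$ is not a root, and apply Lemma \ref{lemobstruction} with $u=f/s$, $\calp=\calo^r$, $\Pi=s^\kappa h$ and $D=s^\sigma$. We must show that every $w$ as in that lemma is zero.

Split $E_u$ into line bundles. By Lemma \ref{lembalanced}, after dividing both tensor factors by $s^\kappa$ we can write $(\Pi\otimes1)w$ as
\[
T=\sum_{j=1}^{p-1}\xi_j\otimes\eta_j.
\]
Here the $\eta_j$ are an $O(d)$-small basis of $\ker A_f$ over $k(x^p)$, and $\xi_j=\sum_i(c_{ij}/D)^Fh_i$ with $\deg c_{ij}\le9d$. The $h_i$, $\xi_j$ and $\eta_j$ form an $O(d)$-system. Lemma \ref{lemobstruction} says that $\mul(T)$ is a combination of $f$ and $f'$ with coefficients of height $O(d)$. By Proposition \ref{propindep}(b), $T$ is antisymmetric, so each $\xi_j$ is exact. Thus $\sum_ic_{ij}h_i^\sigma=0$, and $w=0$ by Corollary \ref{cornorel}.
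\end{proof}

\subsection{Smoothing a node}

We also need information near the boundary of $X_n^*$, where the $h_i$ become dependent. In the limit they may acquire relations over $k[x^p]$. We remove these by modifying the trivial bundle which the $h_i$ span, in the spirit of semistable reduction for vector bundles.

Put $e=9d$. For $(f,h)\in X_n^*$ with $f$ generic, and $1\le j\le e+1$, let
\[
\Lambda_j=\Bigl\{\sum c_i^Fh_i:\deg c_i<j\Bigr\}\subset H^0\bigl((F_*L)(j-1)\bigr).
\]
It has dimension $rj$, by Corollary \ref{cornorel}. Work over the generic locus of $V_n$, and let $\til X$ be the reduced closure of the graph of $(\Lambda_j)_j$ in the product of $X_n$ with the corresponding Grassmannians. Then $\til X$ is proper over the generic locus. It contains the generic part of $X_n^*$, with its reduced structure, as a dense open subset $X^*$.

Let $z\in\til X(k)$ lie over a polynomial with a root $x_0\in\aff^1$ of multiplicity exactly two. Let $\Sigma\subset\aff^1\smallsetminus\{x_0\}$ be a set of at most $d$ points. Let $S=\spec R$ be the strict henselization of $\til X$ at $z$. Over $R$ we factor the binary form $f$ as $su$, where $s$ collects the roots which specialize into $\Sigma\cup\{\infty\}$ or to a multiple root other than $x_0$. Thus $\deg s\le5d$. Let $t$ be an \'etale-local equation on $V_n$ for the smooth branch of the discriminant which corresponds to $x_0$.

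\begin{proposition}
\label{propnode}
Let $S'$ be the strict henselization of $S\times\aff^1$ at $(z,0)$, and let $\tau$ be the coordinate on $\aff^1$. There is a morphism $\Gamma:S'\to S$ such that:
\begin{enumerate}
\item[(a)] $\Gamma$ restricts to the identity on the graph $\tau=t$;
\item[(b)] $\Gamma^*t=\tau$ and $\Gamma^*s=s$;
\item[(c)] the preimages of $X^*$ under $\Gamma$ and under the projection $S'\to S$ coincide.
\end{enumerate}
\end{proposition}

\begin{proof}
Change the coordinate so that $\infty$ is not a root of $f$, and take $s$ monic. The ring $R$ is reduced and $X^*$ is dense in $S$, so identities over $R$ may be checked over $X^*$.

\emph{Step 1: for each $j$, the sum $\sum_{i<p}x^i\Lambda_j$ is direct at $z$.} We use induction on $j$. Put $\Lambda_0=0$ and
\[
\Lambda'_j=\sum_{i<p}x^i\Lambda_{\lceil(j-i)/p\rceil}.
\]
Over $X^*$ this is $\{\sum c_ih_i:\deg c_i<j\}$, so there $A_f\Lambda_j\subset(\Lambda'_j)^\sigma$. The sum defining $\Lambda_j'$ is direct at $z$, trivially for $j=1$ and by induction otherwise. Hence $\Lambda'_j$ is a subbundle, and the inclusion persists at $z$.

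At $z$, let $v$ be a basis of $\Lambda_{j-1}$, and complete it to a basis of $\Lambda_j$ by $\varphi=(\varphi_1,\dots,\varphi_r)$. Since $x^p\Lambda_{j-1}\subset\Lambda_j$, there are constant matrices with $x^pv=B_1v+B_2\varphi$. So $v=(x^p-B_1)^{-1}B_2\varphi$, and every element of $\Lambda_j$ is a $k(x^p)$-combination of the $\varphi_i$ of height $O(d)$. It follows that $\varphi$, together with any $p$ elements of $\Lambda_j$, is an $O(d)$-system. Proposition \ref{propindep}(a) completes the induction.

\emph{Step 2: the limiting bundle.} Define $\calm$ on $\proj^1_R$ by the exact sequence
\[
0\to\Lambda_e\otimes\calo(-1)\to\Lambda_{e+1}\otimes\calo\to\calm(e)\to0,
\]
where the first map is $v\mapsto(b_0x^p-b_1)v$ at the point $(b_0:b_1)$. This map is injective on fibers. So $\calm$ is a vector bundle of rank $r$, and $\calm(e)$ is generated by $H^0(\calm(e))=\Lambda_{e+1}$. The inclusion of $\Lambda_{e+1}$ induces a map $\phi:\calm\to F_*L$.

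Let $\calm^{(p)}$ be the pullback of $\calm$ by the absolute Frobenius of $\proj^1_R$. Taking the adjoint of $\phi$ and applying $\sigma$ gives $\phi^\dagger:\calm^{(p)}\to L$. Since $F_*\calo(p-1)$ is free on $1,x,\dots,x^{p-1}$, Step 1 says that
\begin{equation}
\label{eqsplit}
\phi^\dagger:H^0\bigl(\calm^{(p)}(pe+p-1)\bigr)\to H^0\bigl(L(pe+p-1)\bigr)
\end{equation}
is a split injection of $R$-modules. Likewise $\phi$ is a split injection on $H^0(\calm(e))$.

Over $X^*$ we have $\calm=\calo^r$, with $\phi=h$ and $\phi^\dagger=h^\sigma$. So over $X^*$ there are isomorphisms $\gamma:\calo^r\to\calm$ and $\theta:\calm\to\calm^{(p)}$ with
\begin{equation}
\label{eqtheta}
\phi\gamma=h,\qquad A_f\phi=\phi^\dagger\theta,\qquad\theta\gamma=\gamma^{(p)}.
\end{equation}
Both extend to maps over $R$. Indeed, after twisting by $e$ and by $pe+p-1$ respectively, their sources are globally generated. The maps $h$ and $A_f\phi$ carry global sections into the images of the two split injections, because they do so over $X^*$.

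\emph{Step 3: a deformation problem.} The form $u$ has at most double roots, so $A_u$ is surjective. Let $\calp$ be the fiber product of $A_u:F_*L_s\to L$ and $\phi^\dagger$. It has a projection $\Pi:\calp\to F_*L_s$, and sits in an exact sequence
\[
0\to E_u\to\calp\xrightarrow{\ \pi\ }\calm^{(p)}\to0.
\]
By \eqref{eqtheta}, $\iota=(s^\kappa\phi,\theta)$ maps $\calm$ to $\calp$.

Choose a monic $D_1\in k[x]$ such that $D_1^F$ is prime to $f$ and $D=s^\sigma D_1$ has degree $8d$. Consider, over $R[\tau]$, the pairs $(\til u,\til\Pi)$ near $(u,\Pi)$ which satisfy the following conditions. First, $\til u$ is a polynomial of the same degree as $u$, and $\til\Pi:\calp\to F_*L_s$ is a map, with
\[
\til u\equiv u\pmod{D^F},\qquad\til\Pi\equiv\Pi\pmod D.
\]
As $s^p$ divides $D^F$, the map $\til\phi=s^{-\kappa}\til\Pi\iota$ sends $\calm$ to $F_*L$. It agrees with $\phi$ modulo $s^{\kappa+1}D_1^F$, so $\til\phi^\dagger\equiv\phi^\dagger\bmod D$. Second, we require
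\begin{equation}
\label{eqdeform}
A_{\til u}\til\Pi=\til\phi^\dagger\pi,\qquad t(s\til u)=\tau.
\end{equation}
We claim that the scheme of such pairs is smooth over $R[\tau]$ at the closed point $(u,\Pi)$, $\tau=0$.

Let $B\to B/I$ be a small extension of Artinian local $R[\tau]$-algebras with residue field $k$, and suppose given a solution over $B/I$. Lift $\til u$, keeping its congruence and the equation $t(s\til u)=\tau$. Lift $\til\Pi$, keeping its congruence. The latter is possible because the summands of $\calp$ have degree $O(d)$, so that $\Ext^1(\calp,(F_*L_s)(-D))=0$.

The error in \eqref{eqdeform} lies in $I\otimes\Hom(\calp,L(-D))$. The map $\til\phi^\dagger$ does not depend on the choice of lift, since Frobenius kills $I$. We may change $\til\Pi$, and we may change $\til u$ in admissible directions, which preserve $t$. So it suffices to show that the class of the error in $I\otimes\Ext^1(\calp,E_u(-D))$ is orthogonal to every $w$ as in Lemma \ref{lemobstruction}, applied at $z$.

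Given such a $w$, split $E_u$ and divide by $s^\kappa$ to write $(\Pi\otimes1)w$ as $\sum\xi_j\otimes\eta_j$, as in the proof of Lemma \ref{lemmodel}. The summands of $E_u(-\deg s)(D)$ have degree at most $9d=e$. So the components of $(\pi\otimes1)w$ are sections of twists $\calm^{(p)}(b)$ with $b\le e$, and $D\cdot A_f\xi_j$ is the image of the $j$-th component under $\phi^\dagger$. Hence the $\xi_j$ and $\eta_j$, together with the tuple $\varphi$ of Step 1 for $\Lambda_{e+1}$, form an $O(d)$-system. By Lemma \ref{lemobstruction} and Proposition \ref{propindep}(b), the tensor is antisymmetric. In particular $A_f\xi_j=0$, and \eqref{eqsplit} gives $(\pi\otimes1)w=0$. Thus $w$ is an antisymmetric section of a twist of $E_u\otimes E_u$.

The pairing of the error with $w$ therefore depends only on its restriction to $I\otimes\Ext^1(E_u,E_u(-D))$. Up to sign, that restriction is the obstruction to lifting the isomorphism $\til\Pi:E_u\to E_{\til u}$ from $B/I$ to $B$, compatibly with the identification of the two bundles modulo $D$. The two symplectic forms agree modulo $D$. By Lemma \ref{lembalanced}, the bundle $(\bigwedge^2E_u^\vee)(\deg s-2)(-D)$ has no sections, so the isomorphism is an isometry. As the symplectic group is smooth, it lifts locally to isometries which are the identity modulo $D$. So the obstruction is represented by a cocycle with values in $\mathfrak{sp}(E_u)(-D)$. This consists of symmetric tensors, and it is orthogonal to $w$. The claim is proved.

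\emph{Step 4: the morphism $\Gamma$.} By smoothness, the solution $(u,\Pi)$ over the graph $\tau=t$ extends to a solution over $S'$. Put
\[
\til f=s\til u,\qquad\til h=\til\phi\gamma,\qquad\til\Lambda_j=\til\phi(\Lambda_j),
\]
where $\Lambda_j$ is viewed inside $H^0(\calm(e))$. By \eqref{eqdeform} and \eqref{eqtheta},
\[
A_{\til f}\til h=\til\phi^\dagger\theta\gamma=\til\phi^\dagger\gamma^{(p)}=\til h^\sigma.
\]
The maps $\phi$ and $\til\phi$ are injective on $H^0(\calm(e))$ at every point of $S'$, since they are at the closed point. So $h$ and $\til h$ satisfy the same linear relations at every point, namely those of $\gamma$. Where there are none, the $\til\Lambda_j$ are the subspaces attached to $\til h$. By density, $(\til f,\til h,\til\Lambda_j)$ defines a morphism $\Gamma:S'\to S$, and it satisfies (a), (b) and (c).
\end{proof}

\section{Cohomology}
\label{seccoh}

\subsection{Nodal curves and residues}

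Let $f$ have degree exactly $n$ and at most double roots. The two branches of $y^2=f$ over a double root $x_0$ correspond to the square roots $\beta$ of $f''(x_0)/2$. A \emph{residue datum} assigns a vector in $\ff_p^r$ to each branch, with opposite values on the two branches of a node. If $(f,h)\in X_n$, then evaluating $A_fh=h^\sigma$ at $x_0^p$ gives $\beta^{p-1}h(x_0)=h(x_0)^p$. So the residues $h(x_0)/\beta$ of $h\,dx/y$ form a residue datum.

A \emph{marking} $\mu$ is a list of $|\mu|$ labels from $\ff_p^r\sqcup\{\circ\}$, and $\mu+\mu'$ denotes concatenation. Let $Y(n,\mu)$ parametrize:
\begin{itemize}
\item a polynomial $f$ as above, with a residue datum;
\item for each label $\circ$, a simple root of $f$;
\item for each label $R\in\ff_p^r$, a double root of $f$ and a branch over it with residue $R$.
\end{itemize}
The marked roots are required to be distinct. Residue data form a constructible \'etale sheaf of sets, and we take its \'etale space. Thus $Y(n,\mu)$ is a smooth, non-separated algebraic space. Transverse to the locus where a given unmarked node persists, it is \'etale locally a line with $p^r$ origins.

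Define $X(n,\mu)$ in the same way, with a point of $X_n^*$ over $f$ in place of the residue datum. Taking residues gives a map $X(n,\mu)\to Y(n,\mu)$. In either space, let $\partial$ be the locus where $f$ has an unmarked double root. Denote the complements of $\partial$ by $X^\circ(n,\mu)$ and $Y^\circ(n,\mu)$. In particular, $Y^\circ(n,\emptyset)$ is the space of squarefree polynomials of degree $n$.

Throughout this section we assume that $n\ge C_0(i+|\mu|+1)$, where $i$ is the cohomological degree under discussion and $C_0$ is a large constant. We also discard from $X(n,\mu)$ the locus where $f$ is not generic. By Lemma \ref{lemmodel}, what remains is smooth, and $\partial$ is a normal crossings divisor whose strata are transverse pullbacks of those in $Y(n,\mu)$. The discarded locus has codimension at least $\delta_0n-|\mu|$. By purity, removing further closed sets of codimension greater than $i+3$ does not change the cohomology in question, and we do so without comment.

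Let $M^i(n,\mu)$ be the $i$-th cohomology group of the cone of
\[
R\Gamma(Y(n,\mu))\to R\Gamma(X(n,\mu)),
\]
and define $M^i_\circ(n,\mu)$ likewise from $X^\circ\to Y^\circ$. These groups vanish for $i<0$: the generic hyperelliptic curve is ordinary \cite{GP}, so the maps are dominant.

The Gysin sequences of the stratification by the number of unmarked nodes, and the Leray spectral sequence for the complement of $\partial$, give the following. Here $\bfr$ runs over $(\ff_p^r)^a$.
\begin{enumerate}
\item[(G1)] If $M_\circ^{i-2a}(n,\mu+\bfr)=0$ for all $a\ge0$ and all $\bfr$, then $M^i(n,\mu)=0$.
\item[(G2)] If $M^{i-a}(n,\mu+\bfr)=0$ for all $a\ge0$ and all $\bfr$, then $M_\circ^i(n,\mu)=0$.
\item[(G3)] If $M^b(n,\mu+\bfr)=0$ for all $b<i$, all $a\le i$ and all $\bfr$, then $M^i(n,\mu)\to M^i_\circ(n,\mu)$ is injective.
\end{enumerate}

We write $\bullet$ for a marked node with residue zero and no chosen branch. Thus $M^i(n,\mu+\bullet)$ is a direct summand of the group for the label $0$. By \eqref{eqrules}, the map $(f,h,x_0)\mapsto((x-x_0)^2f,(x-x_0)h)$ gives an identification
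\begin{equation}
\label{eqforget}
X(n+2,\mu+\bullet)=\bigl(X(n,\mu)\times\aff^1\bigr)\smallsetminus\{f(x_0)=0\},
\end{equation}
and similarly for $Y$. So a node with residue zero can be \emph{forgotten}.

\subsection{Three lemmas}

\begin{lemma}
\label{lemlefschetz}
We have $H^i(X(n,\mu),\partial)=0$ and $H^i(Y(n,\mu),\partial)=0$.
\end{lemma}

\begin{proof}
Write $f=f_0\prod(x-x_j)^{e_j}$, where the $x_j$ are the marked roots, and put $n_0=\deg f_0$. Let $P$ be the configuration space of the $x_j$, and put $T_0=(V_{n_0}\smallsetminus0)\times P$. Let $\pi$ be the map from either space to $T_0$, and let $j$ be the inclusion of the complement of $\partial$. We must show that $H^i(T_0,\calg)=0$, where $\calg=R\pi_*j_!\ql$.

We use the standard properties of the perverse $t$-structure \cite[Sec.\ 4]{BBD}, indexed so that the constant sheaf on a smooth variety lies in perverse degree equal to the dimension. Since $j$ is affine, $j_!\ql$ lies in perverse degree $\dim T_0$. The map $\pi$ is separated and quasi-finite for $X$, and \'etale for $Y$. In both cases $\calg$ lies in perverse degrees $\ge\dim T_0$.

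Fix a squarefree polynomial $v$ of degree $m=2i+2+|\mu|$, and let $T\subset T_0$ be defined by the $2m$ linear equations $v^2\mid f_0$. Restriction to a hyperplane lowers perverse degree by at most one, so $\calg|_T$ lies in perverse degrees $\ge\dim T$.

The complex $\calg$ is equivariant for $f_0\mapsto\lambda^2f_0$. So its direct image on $\proj^{n_0}\times P$ commutes with base change, and this image lies in perverse degrees $\ge\dim T_0-1$. Cut successively by the $2m$ hyperplanes, whose complements are affine over $P$. Artin's vanishing theorem gives
\[
H^i(T_0,\calg)=H^i(T,\calg|_T)\qquad\text{for }i<n_0-2m-1.
\]

Call a root of $v$ \emph{good} at a point of $T$ if it is unmarked and has multiplicity exactly two in $f$. Let $T'\subset T$ be the closed set where $f$ is not generic or there are at most $i$ good roots. In the second case, at least $i+2$ roots of $v$ have multiplicity three or more in $f_0$. So $T'$ has codimension greater than $i$ in $T$, and the perverse bound gives $H^i_{T'}(T,\calg|_T)=0$. It remains to show that the stalk of $\calg$ at a point $y\in T\smallsetminus T'$ vanishes in degrees $\le i$.

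For $Y$, the stalk is a tensor product, with one factor for each good root and one further factor in nonnegative degrees. The factor for a good root is the cohomology of a henselian line with $p^r$ origins, relative to those origins. It vanishes in degree zero, and there are more than $i$ such factors.

For $X$, we show that the stalk is zero. It suffices to do so with coefficients $\integ/\ell$. We may also drop the conditions on the residues at the marked nodes, since these only select connected components. Let $x_0$ be a good root, let $\Sigma$ be the set of marked points, and use the notation of Proposition \ref{propnode}.

Near $y$, the map $T_0\to V_n$ is pulled back from a finite map to the space of $s$, namely the choice of the marked points among the roots of $s$. The remaining data which define $X(n,\mu)$, other than the independence of the $h_i$, are also pulled back from the source of this finite map. For the choices of branches, this holds because the units $u(x_j)$ have square roots. The same is true of every branch of $\partial$ other than $t=0$.

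By proper base change along $\til X$, it suffices to show that $R\Gamma(S^\circ,j_!\integ/\ell)=0$ for each point $z$ over $y$, where $S^\circ$ is the pullback of $X(n,\mu)$ to the strict henselization at $(z,y)$. Define $S'^\circ$ from $S'$ in the same way, using the projection. By Proposition \ref{propnode}, $\Gamma$ induces a map $S'^\circ\to S^\circ$ which has a section. So our complex is a direct summand of $R\Gamma(S'^\circ,\Gamma^*j_!\integ/\ell)$.

The sheaf $\Gamma^*j_!\integ/\ell$ is the extension by zero, from $\tau\ne0$, of a sheaf $\calf$ pulled back along the projection. By smooth base change, the cohomology of $\calf$ is unchanged on restriction to $\tau=0$. So the extension by zero has no cohomology.
\end{proof}

The usual resolution of $j_!\ql$ for a normal crossings divisor now gives a spectral sequence with
\begin{equation}
\label{eqss}
E_1^{a,b}=\Bigl(\bigoplus_{\bfr\in(\ff_p^r)^a}M^b(n,\mu+\bfr)\otimes\operatorname{sgn}\Bigr)^{\{\pm1\}^a\rtimes S_a},
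\end{equation}
whose abutment is zero in our range of degrees. Here $\{\pm1\}^a$ exchanges the branches at the new nodes, and $\operatorname{sgn}$ is the sign character of $S_a$.

In the next lemma we display $r$ as a subscript.

\begin{lemma}
\label{lemmany}
Suppose that the label $R=(0,\dots,0,1)$ occurs at least $2i+6$ times in $\mu$. Let $\bar\mu$ be obtained by deleting the last coordinate of each label in $\ff_p^r$. Then forgetting $h_r$ induces isomorphisms
\[
H^b(X^\circ_{r-1}(n,\bar\mu))\to H^b(X^\circ_r(n,\mu))\qquad\text{for }b\le i+1.
\]
\end{lemma}

\begin{proof}
At a node labelled $R$, only $h_r$ has nonzero residue, so it is automatically independent of the other $h_j$. The forgetful map $\pi$ is therefore finite and flat. Its fibers are torsors under $J[p](k)$, where $J$ is the Jacobian of the smooth model $C$ of $y^2=f$. They are nonempty because $J(k)$ is divisible. Write $\pi_*\ql=\ql\oplus\call$.

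Put $m=2i+6$, and let $N$ be the common dimension of the two spaces. By Poincar\'e duality it suffices to show that $H^b_c(\call)=0$ for $b>2N-m/2$. For this purpose we may restore the non-generic locus.

Forget $m$ of the nodes labelled $R$, which have residue zero for $\bar\mu$. The fibers of the resulting map parametrize $m$ points $P_j$, with distinct $x$-coordinates, in an open set $C^\circ\subset C$. It suffices to show that the compactly supported cohomology of $\call$ on each fiber vanishes in degrees greater than $3m/2$.

Let $\bar P$ denote the hyperelliptic conjugate of $P$. Logarithmic differentials with residues $1$ at $P$ and $-1$ at $\bar P$, and no other poles, correspond to solutions of $p\,\Xi=\bar P-P$ in $J$. Up to a universal homeomorphism, they form the pullback of $[p]:J\to J$ along $P\mapsto\bar P-P$. This last map is $-2$ times an Abel--Jacobi map, so the pullback is connected. It thus gives a nontrivial rank one local system $L_\chi$ on $C^\circ$ for each nontrivial character $\chi$ of $J[p](k)$. By additivity of residues, the restriction of $\call$ to the fiber is $\bigoplus_{\chi\ne1}L_\chi^{\boxtimes m}$.

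Push forward to the $x$-coordinates. The extension by zero of the constant sheaf from the complement of the diagonals in $\aff^m$ has a resolution whose term in degree $c$ is a sum of constant sheaves on diagonals of codimension $c$; see \cite[Sec.\ 2]{Looijenga}. Consider a diagonal with $m_1$ singleton blocks and $m_2$ larger blocks, so that $c=m-m_1-m_2$. Since $H^2_c(C^\circ,L_\chi)=0$, it contributes only in degrees at most
\[
c+m_1+2m_2=m+m_2\le3m/2.\qedhere
\]
\end{proof}

The third lemma compares zero and nonzero residues. Fix $i$, $\mu$, a nonzero $R\in\ff_p^r$ and an integer $m>i$, and let $n$ be large in terms of these.

\begin{lemma}
\label{lemcusp}
For each $\bfr\in\{0,R\}^m$ there is a map $\operatorname{sp}_\bfr$ from the long exact cohomology sequence of $X^\circ(n+2m,\mu)\to Y^\circ(n+2m,\mu)$ to that of $X^\circ(n,\mu)\to Y^\circ(n,\mu)$, with the following properties.
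\begin{enumerate}
\item[(a)] The composite $M^i(n+2m,\mu)\to M^i_\circ(n+2m,\mu)\to M^i_\circ(n,\mu)$ factors through restriction to $M^i(n+2m,\mu+\bfr)$.
\item[(b)] Suppose that $\bfr=0$, and that the restriction of a class $\alpha$ is pulled back from $\alpha'\in M^i(n,\mu)$ by forgetting the $m$ nodes. Then the composite in (a) sends $\alpha$ to the image of $\alpha'$.
\item[(c)] The alternating sum $\Delta=\sum_\bfr(-1)^{\#\{j:R_j\ne0\}}\operatorname{sp}_\bfr$ is zero on $H^i(X^\circ)$ and on $H^{i+1}(Y^\circ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\calj$ be the pullback of $\calj_3$ to the $(\tau,a)$-plane along
\[
c=z(z^2+\tau^2z+a).
\]
This cubic has a triple root only at $\tau=a=0$. Let $\calj_0$ be the reduced fiber there, on which $\hat h(0)=0$. The scheme $\calj$ is a complete intersection, and it is smooth away from $\calj_0$, which has codimension two. So $\calj$ is normal.

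For $R'\in\ff_p^r$, let $\calj^{R'}\subset\calj$ be defined by $a=0$ and $\hat h(0)=R'\tau$. These conditions imply the constant term of the equation $A_c\hat h\equiv\hat h^\sigma$. The remaining equations have independent differentials, since $A_c(z\varphi)=zA_{z+\tau^2}\varphi$ when $a=0$. So $\calj^{R'}$ is smooth over the $\tau$-line, and its fiber at $\tau=0$ is $\calj_0$ for every $R'$. Over $\tau\ne0$, the divisor $a=0$ is the disjoint union of the $\calj^{R'}$.

Let $j$ be the inclusion of the locus where $c$ is squarefree, and put $K=(Rj_*\ql)|_{\calj_0}$. By normality, $\mathcal H^0(K)=\ql$. Specialize first to the part of the divisor $a=0$ given by $\calj^{R'}$, and then along $\calj^{R'}$ to $\tau=0$. Both families are smooth, so both complexes of nearby cycles are constant. We obtain a map $s_{R'}:K\to\ql$ which is the identity on $\mathcal H^0$. Hence $s_0-s_R$ factors through the truncation of $K$ in degrees $\ge1$.

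Now consider polynomials $f=f_1c_1\cdots c_m$ of degree $n+2m$ with pairwise coprime factors. Here $c_j$ is the cubic above in the variable $z=x-x_j$, with parameters $(x_j,\tau_j,a_j)$, and $f_1$ carries the marking $\mu$ and has no unmarked multiple roots. Let $W_Y$ parametrize these data together with square roots $\rho_j$ as in Lemma \ref{lemmodel}. Let $W_X$ parametrize in addition an independent tuple $h$ with the residues prescribed by $\mu$.

Let $Z_X\subset W_X$ and $Z_Y\subset W_Y$ be the reduced loci where all $\tau_j$ and $a_j$ vanish. Divide $f$ by $\prod(x-x_j)^2$ and $h$ by $\prod(x-x_j)$. This exhibits $Z_Y$ as a finite \'etale cover of $Y^\circ(n,\mu)$, given by choosing $m$ unmarked roots and the $\rho_j$. It exhibits $Z_X$ as the pullback of this cover to $X^\circ(n,\mu)$.

To define $\operatorname{sp}_\bfr$, first pull back to the part of $W_X\to W_Y$ where the $c_j$ are squarefree. Specialize to the locus where all $a_j=0$, with residues $\bfr$, and then to all $\tau_j=0$. Finally, take the trace of the finite \'etale cover, divided by its degree. Each step is functorial for $W_X\to W_Y$, and so acts on cones.

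The specialization of a class which extends over the special fiber is its restriction. This gives (a). It also gives (b), because for $\bfr=0$ the map which forgets the nodes extends over $\tau_j=0$.

On the cohomology of $Y^\circ$, the map $\operatorname{sp}_\bfr$ does not depend on $\bfr$, so $\Delta=0$ there. By Lemma \ref{lemmodel}, the map $W_X\to\calj^m$ is smooth. By smooth base change and the K\"unneth formula, $\Delta$ on $H^i(X^\circ)$ factors through the map
\[
H^i(Z_X,K^{\boxtimes m})\to H^i(Z_X)
\]
induced by $(s_0-s_R)^{\boxtimes m}$. This factors through the cohomology of a complex concentrated in degrees $\ge m>i$, so it is zero.
\end{proof}

\subsection{The stable cohomology}

\begin{theorem}
\label{thcoh}
There is a constant $C_r$ such that $M^i(n,\mu)=M^i_\circ(n,\mu)=0$ whenever $n\ge C_r(i+|\mu|+1)$. In particular, in this range, pullback is an isomorphism
\[
H^i(Y^\circ(n,\mu))\xrightarrow{\ \sim\ }H^i(X^\circ(n,\mu)).
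\]
\end{theorem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. By (G2) it suffices to treat $M^i$.

Fix $i_0$, and put $t_0=p^r(2i_0+6)$. Let $|\mu|^*$ be the number of labels of $\mu$ which lie in $\ff_p^r\smallsetminus0$, and put
\[
\operatorname{wt}(\mu)=|\mu|+\max(0,t_0-|\mu|^*).
\]
We shall show, for a large constant $C$ independent of $i_0$, and for all $i\le i_0$, that
\begin{equation}
\label{eqclaim}
M^i(n,\mu)=0\qquad\text{if }n\ge C(\operatorname{wt}(\mu)+5i).
\end{equation}
Taking $i=i_0$ then proves the theorem.

Suppose first that $|\mu|^*\ge t_0$. Then some nonzero label occurs at least $2i_0+6$ times, and after a change of basis of $\ff_p^r$ it is $(0,\dots,0,1)$. We have $Y_r^\circ(n,\mu)=Y^\circ_{r-1}(n,\bar\mu)$. So Lemma \ref{lemmany}, the theorem for $r-1$, and (G1) give \eqref{eqclaim}. For large $C$ they give it even with $C/2$ in place of $C$.

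For the remaining $\mu$ we use induction on $i$ and, for fixed $i$, descending induction on $|\mu|^*$. Fix $\mu$ with $|\mu|^*<t_0$. Put $n_1=C(\operatorname{wt}(\mu)+5i)$ and $M(n)=M^i(n,\mu)$. Adding a label raises the weight by at most one, and adding one nonzero label to $\mu$ does not raise it. Thus, for $n\ge n_1$:
\begin{enumerate}
\item[(i)] $M^b(n,\mu+\mu')=0$ if $b<i$ and $|\mu'|\le5(i-b)$;
\item[(ii)] $M^i(n,\mu+\mu')=0$ if $\mu'$ consists of one or two nonzero labels.
\end{enumerate}
In (ii), the weight can rise only if $|\mu+\mu'|^*>t_0$, and that case was settled with $C/2$.

\emph{Forgetting nodes.} The locus removed in \eqref{eqforget} is stratified according to whether $x_0$ is a marked root, an unmarked simple root, or an unmarked double root. The strata are copies of $X(n,\mu)$, the space $X(n,\mu+\circ)$, and the quotient of $\coprod_RX(n,\mu+R)$ by the exchange of branches. The same holds for $Y$. By the Gysin sequences and the induction on $i$, pullback gives isomorphisms
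\begin{equation}
\label{eqbullets}
M(n)\cong M^i(n+2,\mu+\bullet)\cong M^i(n+4,\mu+\bullet+\bullet)\qquad(n\ge n_1-2).
\end{equation}
In the same way, $M^i(n+2,\mu+R+\bullet)\cong M^i(n,\mu+R)=0$ for $R\ne0$ and $n\ge n_1$.

\emph{Stability.} Let $n\ge n_1+2$, and consider the spectral sequence \eqref{eqss}. We have $E_1^{0,i}=M(n)$. By (ii) and \eqref{eqbullets}, $E_1^{1,i}=M(n-2)$. In $E_1^{2,i}$, all terms with a new nonzero label vanish. What remains is the part of $M^i(n,\mu+\bullet+\bullet)$ on which $S_2$ acts by the sign character. This is zero, since by \eqref{eqbullets} every class is pulled back from $M(n-4)$.

By (i), the higher differentials from $E^{0,i}$ and $E^{1,i}$ have zero targets. As the abutment vanishes, the first differential is an isomorphism
\[
U:M(n)\xrightarrow{\ \sim\ }M(n-2)\qquad(n\ge n_1+2).
\]
It therefore suffices to show that $M(n)=0$ for all sufficiently large $n$.

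\emph{Nilpotence.} Put $m=i+1$, and take $n$ so large that both induction hypotheses apply with any $m$ further labels. By (G3), $M(n)$ is a subspace of $M^i_\circ(n,\mu)$.

Let $\alpha\in M(n+2m)$. For $\bfr\ne0$ we have $M^i(n+2m,\mu+\bfr)=0$ by the descending induction, so $\operatorname{sp}_\bfr\alpha=0$ by Lemma \ref{lemcusp}(a). By the definition of $U$, the restriction of $\alpha$ to the locus with $m$ nodes of residue zero is pulled back from $U^m\alpha$. So $\Delta\alpha=U^m\alpha$, by Lemma \ref{lemcusp}(b).

On the other hand, $\Delta$ is zero on the outer terms of the exact sequence
\[
H^i(X^\circ)\to M^i_\circ\to H^{i+1}(Y^\circ),
\]
by Lemma \ref{lemcusp}(c). Hence $\Delta\circ\Delta=0$ on $M^i_\circ(n+4m,\mu)$. So the isomorphism $U^{2m}:M(n+4m)\to M(n)$ is zero, and $M(n)=0$.
\end{proof}

\section{The distribution of \texorpdfstring{$p$}{p}-torsion}
\label{secdist}

\subsection{Moments}

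In this section we restore the non-generic locus to $X^\circ(n,\mu)$. Both $X^\circ(n,\mu)$ and $Y^\circ(n,\mu)$ are then defined over $\ff_p$.

\begin{lemma}
\label{lemcount}
There are $q_0$, $n_0$ and $\delta>0$ such that the following holds for every power $q\ge q_0$ of $p$ and every $n\ge n_0$. Suppose that either $\mu=\emptyset$ and $\alpha\in\gl_r(\ff_p)$, or $\mu$ is a single label in $\ff_p^r$ and $\alpha=1$. Then the number of points of $X^\circ(n,\mu)(k)$ on which the $q$-power Frobenius acts as $\alpha$ is
\[
\#Y^\circ(n,\mu)(\ff_q)\cdot\bigl(1+O(q^{-\delta n})\bigr).
\]
\end{lemma}

\begin{proof}
Let $N$ be the common dimension of $X^\circ$ and $Y^\circ$. The map $X^\circ\to Y^\circ$ is quasi-finite and flat. Its trace map $H^j_c(X^\circ)\to H^j_c(Y^\circ)$ commutes with Frobenius and is invariant under $\alpha$. By Theorem \ref{thcoh} and Poincar\'e duality on the generic locus, it is an isomorphism for $j\ge2N-\delta_1n$, where $\delta_1>0$ is a constant.

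Katz \cite[Thm.\ 12]{Katz} proves that a closed subscheme of $\aff^a$, defined by $b$ equations of degree at most $e$, has total compactly supported Betti number at most $3(e+2)^{a+b}$. The condition that $f$ be squarefree is expressed by the unique solvability of $v_1f+v_2f'=1$ with $\deg v_2<\deg f$. The value of a polynomial at a marked point is computed by $O(n)$ quadratic equations, using Horner's rule.

So $Y^\circ$ is defined by $O(n)$ equations of bounded degree in $O(n)$ variables. The same is true of $X^\circ$ with the independence condition dropped. The dependent locus is stratified by a bounded number of spaces of the same kind with smaller $r$. By induction, the total Betti numbers of $X^\circ$ and $Y^\circ$ are at most $C_1^n$, for a constant $C_1$.

By Deligne \cite{Deligne}, the eigenvalues of Frobenius on $H^j_c$ have absolute value at most $q^{j/2}$. The trace formula shows that the two counts differ by at most $2C_1^nq^{N-\delta_1n/2}$. Since $\#Y^\circ(\ff_q)\gg q^N$, we may take $\delta=\delta_1/4$ and $q_0\ge C_1^{4/\delta_1}$.
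\end{proof}

\begin{theorem}
\label{thmain}
Let $p$ be an odd prime and let $r\ge1$. There are $q_0$, $n_0$ and $\delta>0$, depending only on $p$ and $r$, such that the following hold for every power $q\ge q_0$ of $p$ and every $n\ge n_0$.
\begin{enumerate}
\item[(a)] Let $G$ be a form of $(\integ/p)^r$ over $\ff_q$. As $f$ ranges over the squarefree polynomials of degree $n$ in $\ff_q[x]$, the average number of embeddings of $G$ in $J_f$ over $\ff_q$ is $1+O_{p,r}(q^{-\delta n})$.
\item[(b)] As $f$ ranges over $\mathcal H_n(q)$, the average of $\#\Sur(\Cl_f,(\integ/p)^r)$ is $p^{-r\epsilon(n)}+O_{p,r}(q^{-\delta n})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a basis of $G(k)$, and let $\alpha$ be the matrix of Frobenius. Embeddings of $G$ in $J_f$ correspond to the points of $X^\circ(n,\emptyset)$ over $f$ on which Frobenius acts as $\alpha$. So (a) follows from Lemma \ref{lemcount}.

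Let $n$ be odd. Then $\Cl_f=J_f(\ff_q)$, which has as many surjections onto $(\integ/p)^r$ as injections from it. Rescaling $x$ and $y$ shows that the average does not depend on the leading coefficient of $f$. So (b) follows from (a).

Let $n$ be even. Consider pairs $(f,P)$, where $f$ is a squarefree binary form of degree $n$ over $\ff_q$ and $P$ is a rational point of $y^2=f$ with $y\ne0$. Put
\[
B=J_f(\ff_q)/\ang{P-\bar P}.
\]
By the action of $\gl_2(\ff_q)$, the distribution of $B$ does not depend on the image of $P$ in $\proj^1$. When that image is $\infty$, it is the distribution of $\Cl_f$ on $\mathcal H_n(q)$. When $P$ lies over $x_0\in\aff^1$, we multiply $f$ by $(x-x_0)^2$. For any label $R$, this identifies such pairs with the rational points of $Y^\circ(n+2,R)\sqcup Y^\circ(n+1,R)$.

Let $\Phi$ be the group of logarithmic differentials over $\ff_q$ with no poles outside $P$ and $\bar P$. Those without poles form $J_f[p](\ff_q)$, and a nonzero residue occurs exactly when $P-\bar P\in pJ_f(\ff_q)$. Hence $\#\Phi=p\cdot\#(B/pB)$.

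Apply Lemma \ref{lemcount} in each rank $j\le r$, and sum over the $p^j$ possible labels. The average of $\#\Inj(\ff_p^j,\Phi)$ is $p^j+O(q^{-\delta n})$. So, up to the same error, the average of $\#\Hom(B,\ff_p^r)=p^{-r}(\#\Phi)^r$ is
\[
p^{-r}\sum_j\binom rj_pp^j=\sum_j\binom rj_pp^{-j}.
\]
Since $\#\Hom(B,\ff_p^r)=\sum_j\binom rj_p\#\Sur(B,\ff_p^j)$, part (b) follows by induction on $r$.
\end{proof}

\subsection{Distribution of ranks}

The passage from moments to probabilities is standard; compare \cite{FK}.

\begin{corollary}
\label{corlaw}
Fix an odd prime $p$, an integer $j\ge0$, and $\epsilon\in\{0,1\}$. Let $q$ run through powers of $p$, and $n$ through integers with $\epsilon(n)=\epsilon$. As $\min(n,q)\to\infty$, the proportion of $f\in\mathcal H_n(q)$ for which $\Cl_f[p]\cong(\integ/p)^j$ tends to the Cohen--Lenstra value
\[
\frac{p^{-j\epsilon}}{\#\gl_j(\ff_p)}\prod_{i>j+\epsilon}(1-p^{-i}).
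\]
In particular, the upper and lower densities of such $f$, as $n\to\infty$ with $q$ fixed, both tend to this value as $q\to\infty$.
\end{corollary}

\begin{proof}
Let $m$ denote the rank of $\Cl_f[p]$. By Theorem \ref{thmain}, along any sequence with $\min(n,q)\to\infty$, the average of $\binom mr_p$ tends to $p^{-r\epsilon}/\#\gl_r(\ff_p)$ for every $r$. So the laws of $m$ are tight, each moment is uniformly integrable, and every limit law has these moments. For all $m$ we have
\[
\mathbf 1_{m=j}=\sum_{s\ge0}(-1)^sp^{\binom s2}\binom{j+s}j_p\binom m{j+s}_p.
\]
The expectations of the terms under a limit law are absolutely summable. Their sum is
\[
\frac{p^{-j\epsilon}}{\#\gl_j(\ff_p)}\sum_{s\ge0}\frac{(-p^{-j-\epsilon})^s}{(p-1)(p^2-1)\cdots(p^s-1)},
\]
which is the stated value by Euler's identity.
\end{proof}

\end{document}
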